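\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,framed,enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}
\setenumerate[1]{label=(\arabic*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{innerass}{Assumption}
\newenvironment{ass}[1]{\renewcommand\theinnerass{\textbf{\textsf{#1}}}\innerass}{\endinnerass}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
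\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\rmin}{\rho_{\min}}
\newcommand{\voa}{vertex operator algebra}

\title{An Orbifold Theory without\\ the Positivity Assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every irreducible module of a simple, rational, $C_2$-cofinite \voa{} that is twisted by a non-trivial automorphism of finite order lies strictly above the lowest untwisted conformal weight. This settles two conjectures of M\"oller and removes the positivity assumption from the cyclic orbifold construction. For strongly rational \voa{}s we also show that non-trivial simple currents have positive conformal weight, and that the same holds for all non-trivial irreducible modules if the module category is unitary.
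\end{abstract}

\section*{Introduction}

Many holomorphic \voa{}s, beginning with the Moonshine module \cite{FLM88}, are obtained by \emph{orbifolding}: one passes from a \voa{} $V$ to the fixed points $V^G$ of a finite group of automorphisms and then enlarges $V^G$ by some of its modules. For cyclic $G$ the general theory is due to M\"oller \cite{Moe16} and van Ekeren, M\"oller and Scheithauer \cite{EMS20}. Their construction carries a hypothesis on conformal weights, which has to be checked for each automorphism. In this text we show that it always holds.

\minisec{The Positivity Assumption}
As in \cite{Moe16}, we say \emph{nice} for strongly rational (Assumption~\ref{ass:n}). A nice \voa{} $V$ satisfies the \emph{positivity assumption} if every irreducible module $W\not\cong V$ has conformal weight $\rho(W)>0$ (Assumption~\ref{ass:p}). This is assumed in both the extension theorem and the orbifold construction of \cite{Moe16} (Theorems 3.5.1 and 4.9.2 there). In the latter it amounts to
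\begin{equation*}
\rho(V(g))>0
\end{equation*}
for the irreducible $g$-twisted modules $V(g)$, $g\in G\setminus\{\id\}$, of a holomorphic $V$.

In \cite{Moe18} M\"oller proves $\rho(V(g))\geq0$ and conjectures the strict inequality (Conjecture~1.1 there). If $V$ is holomorphic and $C_2$-cofinite but not of CFT-type, he conjectures $\rho(V(g))>\rho(V)$ (Conjecture~2.2 there). He verifies his conjectures for permutation automorphisms and for a class of automorphisms of lattice \voa{}s.

Two recent results are closely related. Riesen \cite{Rie26}, building on \cite{Miy15,CM16,McR21}, shows that $V^G$ is nice for every nice $V$ and every finite group $G$. In \cite{Rib26}, Theorem~6.4, it is shown that all conformal weights of a nice \voa{} with pseudo-unitary module category are non-negative. These statements leave room for a second irreducible module of weight zero, and this is the case that has to be excluded.

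\minisec{Twisted Modules}
Let $V$ be simple, rational and $C_2$-cofinite and let $\rmin(V)$ be the least conformal weight of an irreducible $V$-module. Our main result (Theorem~\ref{thm:main}) states that
\begin{equation*}
\operatorname{Re}\rho(M)>\rmin(V)
\end{equation*}
for every automorphism $g\neq\id$ of finite order and every irreducible $g$-twisted module $M$. We do not assume $V$ to be holomorphic, self-contragredient, unitary or of CFT-type. Both conjectures are special cases.

It follows that the positivity assumption passes from $V$ to $V^G$ for every finite group $G$ (Theorem~\ref{thm:descent}) and that the cyclic orbifold construction is unconditional (Theorem~\ref{thm:orb}). For nice, holomorphic $V$ and $g$ of order $n\geq2$ we obtain $\rho(V(g))\geq1/n^2$, which is optimal for every $n$.

\minisec{Simple Currents and Unitary Categories}
We then have two criteria that do not refer to automorphisms. First, every simple current $J\not\cong V$ of a nice \voa{} has $\rho(J)>0$ (Theorem~\ref{thm:sc}). So the positivity assumption is also redundant in the extension theorem. Second, a nice \voa{} satisfies the positivity assumption whenever its module category is unitary (Theorem~\ref{thm:unitary}). This is a hypothesis on the abstract braided category and requires no inner product on $V$.

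\minisec{Method}
The results on twisted modules and simple currents rest on one inequality between graded dimensions (Proposition~\ref{prop:ineq}). If two fields have the vacuum as the leading term of their operator product, then no non-zero vector is annihilated by all the low modes of both. This bounds the size of one sector by those of two neighbouring sectors, up to polynomial factors. The familiar tensor-power trick removes these factors and leaves a convexity property of the logarithms of the characters. We convert it into a statement on conformal weights by comparing characters under $\tau\mapsto-1/\tau$, as in \cite{DJX13,Moe18}. The result on unitary categories uses the maximum principle for four-point functions instead.

\section*{Outlook}

The positivity assumption fails for some nice \voa{}s, such as the Virasoro minimal model of central charge $-22/5$. The natural substitute is the following folklore statement (cf.\ \cite{Gan03}):
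\begin{conj*}
A nice \voa{} $V$ has exactly one irreducible module of conformal weight $\rmin(V)$, and its lowest-weight space is one-dimensional.
\end{conj*}
We prove this if the module category is unitary or all irreducible modules are simple currents, and Theorem~\ref{thm:descent} shows that it passes from $V$ to $V^G$. We do not prove it in general. In particular, we cannot replace ``unitary'' by ``pseudo-unitary'' in Theorem~\ref{thm:unitary}.

\section{Preliminaries}

In this section we fix the notation and state the results from the literature on which the proofs depend. For the basic definitions see \cite{FHL93,LL04} and \cite{Moe16}, Chapter~1. \emph{Module} means ordinary module, and $\Irr(V)$ is the set of irreducible $V$-modules up to isomorphism.

\begin{ass}{N}[Niceness]\label{ass:n}
$V$ is a simple, self-contragredient, rational and $C_2$-cofinite \voa{} of CFT-type.
\end{ass}
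\begin{ass}{P}[Positivity]\label{ass:p}
$\rho(V)=0$, and $\rho(W)>0$ for all other $W\in\Irr(V)$.
\end{ass}

\minisec{Graded Spaces}
A \emph{graded space} is a complex vector space $M=\bigoplus_{\nu\in\R}M_\nu$ such that $M_{\leq d}:=\bigoplus_{\nu\leq d}M_\nu$ is finite-dimensional for all $d$. We write $M'$ for the graded dual, $\overline{M}=\prod_\nu M_\nu$ for the completion and $(w)_\nu$ for the component of weight $\nu$ of $w\in\overline{M}$. For $0<q<1$ we set
\begin{equation*}
Z_M(q):=\sum_\nu\dim(M_\nu)q^\nu.
\end{equation*}
The character of a possibly twisted module $W$ is $\ch_W(\tau)=\tr_W\e^{2\pi\ii\tau(L_0-c/24)}$.

\minisec{Modular Invariance}
Let $g$ be an automorphism of $V$ of order $n$. An irreducible $V$-module $W$ is \emph{$g$-stable} if there is a linear automorphism $\phi_W$ of $W$ with $\phi_WY_W(v,x)\phi_W^{-1}=Y_W(gv,x)$ for all $v\in V$. By Schur's lemma we may, and always will, assume that $\phi_W^n=\id$.

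\begin{thm}[\cite{Zhu96}, \cite{DLM00}, Theorems 5.4, 8.1, 10.1 and 11.3]\label{thm:modinv}
Let $V$ be rational and $C_2$-cofinite.
\begin{enumerate}
\item The central charge $c$ and the weights $\rho(W)$, $W\in\Irr(V)$, are rational. The characters converge on the upper half-plane and satisfy $\ch_W(-1/\tau)=\sum_{U\in\Irr(V)}\Sm_{W,U}\ch_U(\tau)$, where $\Sm$ is Zhu's $S$-matrix.
\item Let $g$ have finite order and let $M$ be an irreducible $g$-twisted module. Then $\ch_M$ converges, and $\ch_M(-1/\tau)$ is a linear combination of the functions $\tr_W\phi_W\e^{2\pi\ii\tau(L_0-c/24)}$ for the $g$-stable $W\in\Irr(V)$.
\end{enumerate}
\end{thm}
With the opposite sign convention for twisted modules, $\phi_W^{-1}$ replaces $\phi_W$. This makes no difference below.

\minisec{Module Category}
We write $\Y$ for the canonical intertwining operator of any fusion product.

\begin{thm}[\cite{Hua05,Hua08a,Hua08b}]\label{thm:huang}
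Let $V$ satisfy Assumption~\ref{ass:n}. Then the $V$-modules form a modular tensor category $\Rep(V)$, and:
\begin{enumerate}
\item\label{it:verlinde} $\Sm$ is symmetric, $\Sm^2$ is the permutation matrix of $W\mapsto W'$ and $\Sm_{V,U}\neq0$. The maps $\chi_U(W):=\Sm_{W,U}/\Sm_{V,U}$, $U\in\Irr(V)$, are exactly the characters of the fusion algebra, and $\chi_V$ is the categorical dimension $\dim$.
\item\label{it:blocks} Let $W^1,W^2,W^3$ be modules and $T:=W^1\boxtimes(W^2\boxtimes W^3)$. For $w_i\in W^i$ and $t'\in T'$ the series
\begin{align*}
&\langle t',\Y(w_1,1)\Y(w_2,x)w_3\rangle,&&0<|x|<1,\\
&\langle t',\alpha\,\Y(\Y(w_1,1-x)w_2,x)w_3\rangle,&&0<|1-x|<|x|,\\
&\langle t',\beta\,\Y(w_2,x)\Y(w_1,1)w_3\rangle,&&|x|>1,
\end{align*}
converge absolutely to branches of one multi-valued holomorphic function on $\CC\setminus\{0,1\}$. With real logarithms, the first two agree on $(1/2,1)$, and the third on $(1,\infty)$ is their continuation through the upper half-plane. Here $\alpha$ is the associativity isomorphism. The isomorphism $\beta$ and the automorphisms of $T$ describing the monodromy are composed of associativity and braiding isomorphisms and their inverses. They do not depend on the vectors.
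\end{enumerate}
\end{thm}

We need two explicit formul\ae{} (see \cite{Hua08b} or \cite{Moe16}, Section~3.3). The braiding maps $\Y(w_1,1)w_2$ to $\e^{L_{-1}}\Y(w_2,\e^{\pi\ii})w_1$. For irreducible $U$ the evaluation $\ev\colon U'\boxtimes U\to V$ satisfies
\begin{equation}\label{eq:ev}
\ev\,(\Y(u',1)u)_0=\kappa_U\langle u',u\rangle\vac
\end{equation}
for all vectors $u\in U$ and $u'\in U'$ of lowest weight, with a constant $\kappa_U\neq0$.

\section{A Character Inequality}

In this section we isolate the linear algebra behind the two expansions of a four-point function and derive an inequality of graded dimensions from it.

\begin{defi}[Crossing Datum]\label{defi:crossing}
Let $M$, $M^+$ and $M^-$ be graded spaces. A \emph{crossing datum} for $(M,M^+,M^-)$ consists of $\gamma\in\R$, $m\in\Z_{\geq0}$ and linear maps
\begin{equation*}
A\colon M\to\overline{M^+},\quad\tilde B_i\colon M^+\to\overline{M},\quad B_i\colon M\to\overline{M^-},\quad\tilde A\colon M^-\to\overline{M},
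\end{equation*}
$i=0,\ldots,m$, with the following property. For all homogeneous $u\in M$ and $u'\in M'$ the formal series
\begin{gather}
\sum_{i=0}^m(1-x)^{\gamma+i}\sum_\nu x^{\nu-\wt(u)}\langle u',\tilde B_i(Au)_\nu\rangle,\label{eq:zero}\\
\sum_{i=0}^m(x-1)^{\gamma+i}\sum_\nu x^{\wt(u')-\nu}\langle u',\tilde A(B_iu)_\nu\rangle\label{eq:infty}
\end{gather}
are equal to the same finite sum $P(x)$ of real powers of $x$, and $P(1)=\langle u',u\rangle$. The binomials are expanded in ascending powers of $x$ in \eqref{eq:zero} and in descending powers in \eqref{eq:infty}. We call $K:=\gamma+m$ the \emph{width} of the datum.
\end{defi}

\minisec{Step: Counting Dimensions}
\begin{lem}\label{lem:count}
Consider a crossing datum of width $K$ and real numbers $K_\pm$ with $K_++K_-=K$. Then for all $d\in\R$,
\begin{equation*}
\dim(M_d)\leq\dim(M^+_{\leq d+K_+})+(m+1)\dim(M^-_{\leq d+K_-}).
\end{equation*}
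\end{lem}
\begin{proof}
Let $u\in M_d$ be such that $(Au)_\nu=0$ for $\nu\leq d+K_+$ and $(B_iu)_\nu=0$ for $\nu\leq d+K_-$ and all $i$. It suffices to show that $u=0$. Let $u'\in M'$ have weight $d$. All exponents in \eqref{eq:zero} are greater than $K_+$. All exponents in \eqref{eq:infty} are less than $\gamma+m-K_-=K_+$. Hence $P=0$, so that $\langle u',u\rangle=P(1)=0$.
\end{proof}

\minisec{Step: Tensor Powers}
Two crossing data, distinguished by upper indices, give one for the tensor products of the spaces. Indeed, set $\gamma:=\gamma^{(1)}+\gamma^{(2)}$, $m:=m^{(1)}+m^{(2)}$ and
\begin{equation*}
A:=A^{(1)}\otimes A^{(2)},\qquad B_i:=\sum_{j+l=i}B^{(1)}_j\otimes B^{(2)}_l,
\end{equation*}
and define $\tilde A$ and $\tilde B_i$ likewise. On tensor products of homogeneous vectors, \eqref{eq:zero} and \eqref{eq:infty} are the products of the corresponding series for the two factors. The required property follows by bilinearity. In particular, the $k$-th tensor power of a datum has parameters $k\gamma$ and $km$ and width $kK$.

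\begin{prop}[Character Inequality]\label{prop:ineq}
Suppose that $(M,M^+,M^-)$ has a crossing datum of width $K$. Then
\begin{equation*}
Z_M(q)^2\leq q^{-K}Z_{M^+}(q)Z_{M^-}(q)
\end{equation*}
for all $0<q<1$ at which $Z_{M^+}$ and $Z_{M^-}$ converge.
\end{prop}
\begin{proof}
If $M^+$ or $M^-$ vanishes, then always $P=0$ and hence $M=\{0\}$. Otherwise we can choose $K_\pm\in\R$ with $K_++K_-=K$ and
\begin{equation*}
q^{-K_+}Z_{M^+}(q)=q^{-K_-}Z_{M^-}(q)=:R.
\end{equation*}
Then $R^2$ is the right-hand side of the assertion. Any graded space $N$ satisfies $\dim(N_{\leq d})\leq q^{-d}Z_N(q)$. So Lemma~\ref{lem:count}, applied to the $k$-th tensor power and the numbers $kK_\pm$, gives
\begin{equation*}
q^d\dim((M^{\otimes k})_d)\leq(km+2)R^k
\end{equation*}
for all $d$. Let $N\subseteq M$ be the sum of $t$ of the weight spaces. At most $(k+1)^t$ weights occur in $N^{\otimes k}$, and therefore
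\begin{equation*}
Z_N(q)^k\leq(k+1)^t(km+2)R^k.
\end{equation*}
Taking $k$-th roots and letting $k\to\infty$ yields $Z_N(q)\leq R$. Since $N$ was arbitrary, $Z_M(q)\leq R$.
\end{proof}

\section{Twisted Modules}

In this section we show that the eigenspaces of an automorphism of finite order have asymptotically the same size, and we deduce the main result.

Let $V$ be a simple \voa{} and $g$ an automorphism of order $n\geq2$. We set $\xi:=\e^{2\pi\ii/n}$. For a $g$-stable irreducible module $W$ and $s\in\Z_n$ let $W^s$ be the $\xi^s$-eigenspace of $\phi_W$. We grade $W$ and all $W^s$ by $L_0-\rho(W)$. For $W=V$ we take $\phi_V=g$. The space $V^1$ is non-zero by \cite{DM97}.

\minisec{Step: Vacuum Coefficient}
The next lemma is standard if $V$ is of CFT-type (cf.\ \cite{Rie26}, Section~4). We need it in the presence of negative weights. Its components refer to the $L_0$-grading.

\begin{lem}\label{lem:vacuum}
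Let $a\in V$ be non-zero. Then there is a $b\in V$ with $(Y(b,1)a)_0=\vac$ and $(Y(b,1)a)_\nu=0$ for all $\nu<0$.
\end{lem}
\begin{proof}
Let $I$ be the space of all $\lambda\in V'$ with $\langle\lambda,Y(b,1)a\rangle=0$ for all $b\in V$. For $\lambda\in I$ and $v,b\in V$ the series $\langle\lambda,Y(v,z)Y(b,1)a\rangle$ is the expansion at infinity of a rational function in $z$. The expansion of this function at $z=1$ is $\langle\lambda,Y(Y(v,z-1)b,1)a\rangle=0$. So the function vanishes, and $I$ is stable under the transposes of all modes. Hence $I$ is a submodule of $V'$.

The module $V'$ is irreducible (\cite{FHL93}, Proposition~5.3.2), and $I\neq V'$ because $Y(\vac,1)a=a$. Thus $I=\{0\}$. It follows that $b\mapsto\sum_{\nu\leq0}(Y(b,1)a)_\nu$ maps $V$ onto the finite-dimensional space $V_{\leq0}$.
\end{proof}

\minisec{Step: Convexity}
\begin{prop}\label{prop:convex}
There is a $K\geq0$ such that for every $g$-stable irreducible module $W$ and all $s\in\Z_n$ the triple $(W^s,W^{s+1},W^{s-1})$ has a crossing datum of width $K$.
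\end{prop}
\begin{proof}
Let $a\in V^1$ be non-zero of $L_0$-weight $h$ and choose $b$ as in Lemma~\ref{lem:vacuum}. After projecting $b$ onto an eigenspace of $g$ we may assume that $gb=\xi^{-1}b$. Write $b=b_0+\ldots+b_m$ with $b_i$ of $L_0$-weight $\gamma+i-h$, where $\gamma\in\Z$. We allow $b_i=0$ and can thus arrange that $K:=\gamma+m\geq0$. Then
\begin{equation}\label{eq:ope}
\sum_{i=0}^my^{\gamma+i}Y(b_i,y)a=\sum_\nu y^\nu(Y(b,1)a)_\nu\in\vac+yV[[y]].
\end{equation}

Let $u\in W^s$ and $u'\in(W^s)'$ be homogeneous. By the duality properties of modules \cite{FHL93} there are rational functions $F_i(x)$, regular on $\CC\setminus\{0,1\}$, that are represented near $0$, $1$ and $\infty$ by
\begin{gather*}
\langle u',Y_W(b_i,1)Y_W(a,x)u\rangle,\qquad\langle u',Y_W(Y(b_i,1-x)a,x)u\rangle,\\
\langle u',Y_W(a,x)Y_W(b_i,1)u\rangle,
\end{gather*}
respectively. Set
\begin{equation*}
P(x):=x^h\sum_{i=0}^m(1-x)^{\gamma+i}F_i(x).
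\end{equation*}
By \eqref{eq:ope} the function $P$ is regular at $x=1$ with value $\langle u',u\rangle$. Hence it is a Laurent polynomial. Since $x^hY_W(a,x)=x^{L_0}Y_W(a,1)x^{-L_0}$, its expansions at $0$ and $\infty$ are \eqref{eq:zero} and \eqref{eq:infty}, where $A$ and $\tilde A$ are restrictions of $Y_W(a,1)$, $\tilde B_i$ is a restriction of $Y_W(b_i,1)$ and $B_i$ is one of $(-1)^{\gamma+i}Y_W(b_i,1)$.
\end{proof}

\begin{thm}[Equidistribution]\label{thm:equi}
Let $V$ be a simple \voa{} and $g$ an automorphism of order $n\geq2$. Let $W$ be a $g$-stable irreducible module such that $Z_W(q)$ converges for $0<q<1$. Then, with $K$ as above,
\begin{equation*}
\left|\tr_W\phi_Wq^{L_0-\rho(W)}\right|\leq\left(q^{-Kn^2/8}-1\right)Z_W(q)
\end{equation*}
for $0<q<1$. In particular, the left-hand side is $O(1-q)Z_W(q)$ as $q\to1$.
\end{thm}
\begin{proof}
Write $z_s:=Z_{W^s}(q)$. Propositions \ref{prop:ineq} and \ref{prop:convex} give $z_s^2\leq q^{-K}z_{s+1}z_{s-1}$ for all $s\in\Z$. If one $z_s$ vanished, all would vanish. So all are positive. For fixed $r\in\Z$ the function
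\begin{equation*}
s\mapsto\log(z_s)+\frac{K}{2}\log(1/q)(s-r)(s-r-n)
\end{equation*}
is therefore convex on $\Z$. It takes the value $\log(z_r)$ at $s=r$ and at $s=r+n$, and so it is at most $\log(z_r)$ in between. Hence $z_s\leq q^{-Kn^2/8}z_r$ for all $r$ and $s$, which implies $|z_s-z_0|\leq(q^{-Kn^2/8}-1)z_s$. The trace in question equals $\sum_{s\in\Z_n}\xi^sz_s=\sum_{s\in\Z_n}\xi^s(z_s-z_0)$, and the claim follows.
\end{proof}

As a by-product we can compute quantum dimensions. In \cite{DJX13}, Theorem~6.3, the following formula is obtained under rationality, $C_2$-cofiniteness and positivity hypotheses.

\begin{cor}
Let $V$ be a simple \voa{} such that $Z_V(q)$ converges for $0<q<1$, and let $G$ be a finite group of automorphisms. For an irreducible character $\chi$ of $G$ let $V_\chi$ be its multiplicity space in $V$. Then $Z_{V_\chi}(q)/Z_{V^G}(q)\to\chi(1)$ as $q\to1$.
\end{cor}
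\begin{proof}
By character orthogonality and Theorem~\ref{thm:equi},
\begin{equation*}
Z_{V_\chi}(q)=\frac{1}{|G|}\sum_{g\in G}\overline{\chi(g)}\tr_Vgq^{L_0-\rho(V)}=\left(\frac{\chi(1)}{|G|}+O(1-q)\right)Z_V(q).\qedhere
\end{equation*}
\end{proof}

\minisec{Main Result}
\begin{oframed}
\begin{thm}[Main Result]\label{thm:main}
Let $V$ be a simple, rational, $C_2$-cofinite \voa{} and $g\neq\id$ an automorphism of finite order. Then every irreducible $g$-twisted $V$-module $M$ satisfies
\begin{equation*}
\operatorname{Re}\rho(M)>\rmin(V)=\min_{W\in\Irr(V)}\rho(W).
\end{equation*}
\end{thm}
\end{oframed}
\begin{proof}
Let $t\to\infty$. By Theorem~\ref{thm:modinv}, $\ch_M(\ii t)$ is a fixed linear combination of the traces $\tr_W\phi_Wq^{L_0-c/24}$ at $q=\e^{-2\pi/t}$. As $1-q=O(1/t)$, Theorem~\ref{thm:equi} gives
\begin{equation*}
|\ch_M(\ii t)|=O(1/t)\sum_{W\in\Irr(V)}\ch_W(\ii/t).
\end{equation*}
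Each $\ch_W(\ii/t)=\sum_U\Sm_{W,U}\ch_U(\ii t)$ is $O(\e^{-2\pi t(\rmin(V)-c/24)})$. On the other hand, the weights of $M$ differ from $\rho(M)$ by non-negative real numbers, so that $|\ch_M(\ii t)|\geq\e^{-2\pi t(\operatorname{Re}\rho(M)-c/24)}$. Together this shows that
\begin{equation*}
\e^{-2\pi t(\operatorname{Re}\rho(M)-\rmin(V))}=O(1/t),
\end{equation*}
which is only possible if $\operatorname{Re}\rho(M)>\rmin(V)$.
\end{proof}

If $V$ is holomorphic and $C_2$-cofinite, then $\rmin(V)=\rho(V)$ and $\rho(V(g))$ is rational (\cite{DLM00}, Theorem~1.2). We obtain Conjectures 1.1 and 2.2 of \cite{Moe18}:
\begin{cor}\label{cor:conj}
Let $V$ be a holomorphic, $C_2$-cofinite \voa{} and $g\neq\id$ an automorphism of finite order. Then $\rho(V(g))>\rho(V)$. If $V$ is of CFT-type, then $\rho(V(g))>0$.
\end{cor}

\section{Simple Currents}

In this section we apply the character inequality to intertwining operators. Let $V$ satisfy Assumption~\ref{ass:n} and let $J$ be a simple current. Then $J'\boxtimes J\cong V$, so $J'$ is a simple current as well and $J^{\boxtimes n}\cong V$ for some $n\geq1$. All modules are now graded by $L_0$.

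\begin{prop}\label{prop:scineq}
For every $W\in\Irr(V)$ and $0<q<1$,
\begin{equation*}
Z_W(q)^2\leq q^{-2\rho(J)}Z_{J\boxtimes W}(q)Z_{J'\boxtimes W}(q).
\end{equation*}
\end{prop}
For lattice \voa{}s this is the Cauchy--Schwarz inequality for theta series.
\begin{proof}
Let $h:=\rho(J)$. By \eqref{eq:ev}, and since $V$ is of CFT-type, there are $a\in J_h$ and $b\in J'_h$ with
\begin{equation*}
\ev\,\Y(b,y)a\in y^{-2h}(\vac+yV[[y]]).
\end{equation*}
We apply item~\ref{it:blocks} of Theorem~\ref{thm:huang} to $(J',J,W)$ and identify $T$ with $W$ by means of $\alpha$, $\ev$ and the left unit isomorphism. For homogeneous $u\in W$ and $u'\in W'$ we obtain a multi-valued function $F(x)$ represented near $0$, $1$ and $\infty$ by
\begin{gather*}
\langle u',\Y_1(b,1)\Y_2(a,x)u\rangle,\qquad\langle u',Y_W(\ev\,\Y(b,1-x)a,x)u\rangle,\\
\langle u',\Y_3(a,x)\Y_4(b,1)u\rangle.
\end{gather*}
The intertwining operators $\Y_1,\ldots,\Y_4$ do not depend on $u$ and $u'$. The intermediate modules of the two products are $J\boxtimes W$ and $J'\boxtimes W$, respectively.

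Set $P(x):=x^h(1-x)^{2h}F(x)$ on $(0,1)$. The second series shows that $P$ is holomorphic near $x=1$ with $P(1)=\langle u',u\rangle$. Since $J\boxtimes W$ is irreducible, the exponents of $P$ at $x=0$ lie in a single coset $\lambda+\Z$. So $x^{-\lambda}P(x)$ has trivial monodromy around $0$ and $1$ and is holomorphic on $\CC\setminus\{0\}$. By the first and third series it has at most poles at $0$ and $\infty$. Hence it is a Laurent polynomial.

Continuation through the upper half-plane turns $(1-x)^{2h}$ into $\e^{-2\pi\ii h}(x-1)^{2h}$. Therefore the expansions of $P$ at $0$ and $\infty$ are \eqref{eq:zero} and \eqref{eq:infty} with $m=0$, $\gamma=2h$ and
\begin{equation*}
A=\Y_2(a,1),\quad\tilde B_0=\Y_1(b,1),\quad B_0=\e^{-2\pi\ii h}\Y_4(b,1),\quad\tilde A=\Y_3(a,1).
\end{equation*}
This is a crossing datum of width $2h$ for $(W,J\boxtimes W,J'\boxtimes W)$, and Proposition~\ref{prop:ineq} applies.
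\end{proof}

\begin{oframed}
\begin{thm}\label{thm:sc}
Let $V$ satisfy Assumption~\ref{ass:n} and let $J\not\cong V$ be a simple current. Then $\rho(J)>0$.
\end{thm}
\end{oframed}
\begin{proof}
Fix $W\in\Irr(V)$ and $0<q<1$ and set $z_s:=Z_{J^{\boxtimes s}\boxtimes W}(q)$ for $s\in\Z_n$. Proposition~\ref{prop:scineq} gives $z_s^2\leq q^{-2\rho(J)}z_{s+1}z_{s-1}$. Multiplying these $n$ inequalities yields $1\leq q^{-2n\rho(J)}$, so $\rho(J)\geq0$.

Suppose that $\rho(J)=0$. Then $\log(z_s)$ is convex and periodic in $s$, and hence constant. Thus $\ch_{J\boxtimes W}=\ch_W$ for all $W\in\Irr(V)$. We replace $\tau$ by $-1/\tau$ and use $\Sm_{J\boxtimes W,U}=\chi_U(J)\Sm_{W,U}$ to get
\begin{equation*}
\sum_{U\in\Irr(V)}\Sm_{W,U}(\chi_U(J)-1)\ch_U(\tau)=0
\end{equation*}
for all $W$. Since $\Sm$ is invertible and $\ch_U\neq0$, it follows that $\chi_U(J)=1$ for all $U$. So the rows of $\Sm$ indexed by $J$ and $V$ agree, and $J\cong V$.
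\end{proof}

\begin{cor}[Group-Like Fusion]\label{cor:grouplike}
Let $V$ satisfy Assumption~\ref{ass:n} and suppose that all irreducible modules are simple currents. Then $V$ satisfies Assumption~\ref{ass:p}.
\end{cor}
Consequently, Assumption~\ref{ass:p} can be deleted from Theorems 2.2.7, 2.2.11, 3.2.3 and 3.5.1 of \cite{Moe16}. These describe the quadratic form on the fusion group, Zhu's representation, the abelian intertwining algebra and the extensions of $V$.

\section{Unitary Module Categories}

In this section we derive the positivity assumption from a property of $\Rep(V)$ alone. We call $\Rep(V)$ \emph{unitary} if it has the structure of a $C^*$-tensor category for which the associativity, unit and braiding isomorphisms are unitary. It is then \emph{pseudo-unitary}, i.e.\ $\dim(W)^2=\FP(W)^2$ for all $W\in\Irr(V)$, where $\FP$ is the Frobenius--Perron dimension (see \cite{ENO05}).

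\minisec{Step: Non-Negativity}
The following statement is known (\cite{Rib26}, Theorem~6.4). We include a short derivation from Theorem~\ref{thm:sc}, comparing characters in the manner of \cite{Gan03}.

\begin{prop}\label{prop:pseudo}
Let $V$ satisfy Assumption~\ref{ass:n} and let $\Rep(V)$ be pseudo-unitary. Then $\dim=\FP$ and $\rmin(V)=0$.
\end{prop}
\begin{proof}
By item~\ref{it:verlinde} of Theorem~\ref{thm:huang}, $\FP=\chi_N$ for some $N\in\Irr(V)$. Moreover, $\sum_W\chi_U(W)^2=(\Sm^2)_{U,U}/\Sm_{V,U}^2$ for all $U$. For $U=N$ and $U=V$ the left-hand sides are positive and equal. Hence $N'\cong N$ and $\Sm_{V,N}^2=\Sm_{V,V}^2$. So $\FP(N)^2=\dim(N)^2=1$, and $N$ is a simple current. For $t>0$ we have
\begin{equation*}
\sum_{W\in\Irr(V)}\FP(W)\ch_W(\ii/t)=\frac{\ch_N(\ii t)}{\Sm_{V,N}}.
\end{equation*}
Every $\ch_U(\ii t)$ is a fixed linear combination of the positive numbers $\ch_W(\ii/t)$ and is therefore $O(\ch_N(\ii t))$ as $t\to\infty$. Thus $\rho(N)=\rmin(V)\leq0$, and $N\cong V$ by Theorem~\ref{thm:sc}.
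\end{proof}

\minisec{Step: Products in Weight Zero}
From now on let $V$ satisfy Assumption~\ref{ass:n} and let $\Rep(V)$ be unitary. Then no module contains a vector of negative weight. For vectors $w_i\in W^i$ of weight zero we define
\begin{equation*}
\mu(w_1,w_2):=(\Y(w_1,1)w_2)_0\in(W^1\boxtimes W^2)_0.
\end{equation*}
This is natural in $W^1$ and $W^2$. The formula for the braiding shows that it maps $\mu(w_1,w_2)$ to $\mu(w_2,w_1)$. The unit isomorphisms map $\mu(\vac,w)$ and $\mu(w,\vac)$ to $w$.

\begin{lem}\label{lem:assoc}
For $w_1,w_2,w_3$ of weight zero, $\mu(w_1,\mu(w_2,w_3))=\alpha\,\mu(\mu(w_1,w_2),w_3)$.
\end{lem}
\begin{proof}
In the notation of Theorem~\ref{thm:huang} consider the multi-valued holomorphic function $\Phi(x):=(\Y(w_1,1)\Y(w_2,x)w_3)_0$ with values in the finite-dimensional space $T_0$. Its monodromy lies in the compact group of unitary automorphisms of $T$. Choose an inner product on $T_0$ invariant under this group. Then $\|\Phi\|^2$ is a single-valued function on $\CC\setminus\{0,1\}$, and it is subharmonic since $\partial\bar\partial\|\Phi\|^2=\|\Phi'\|^2$.

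Near $0$, $1$ and $\infty$, branches of $\Phi$ are given by
\begin{gather*}
\sum_\nu x^\nu\bigl(\Y(w_1,1)(\Y(w_2,1)w_3)_\nu\bigr)_0,\\
\alpha\sum_\nu\Bigl(\frac{1-x}{x}\Bigr)^\nu\bigl(\Y((\Y(w_1,1)w_2)_\nu,1)w_3\bigr)_0,\\
\beta\sum_\nu x^{-\nu}\bigl(\Y(w_2,1)(\Y(w_1,1)w_3)_\nu\bigr)_0.
\end{gather*}
Only $\nu\geq0$ occur, so $\|\Phi\|^2$ is bounded. A bounded subharmonic function on the sphere with three punctures is constant. Hence $\Phi'=0$. The two sides of the assertion are the limits of $\Phi$ at the two ends of the interval $(0,1)$.
\end{proof}

\minisec{Step: Frobenius Algebra}
Let $C:=\bigoplus_{U\in\Irr(V)}U\otimes(U_0)^*$, and let $e\in C_0$ be the sum of the canonical elements of the spaces $U_0\otimes(U_0)^*$. By Schur's lemma, $f\mapsto f(e)$ is a bijection $\Hom_V(C,W)\to W_0$ for every module $W$. So there are unique morphisms $\Delta\colon C\to C\boxtimes C$ and $\varepsilon\colon C\to V$ with
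\begin{equation*}
\Delta(e)=\mu(e,e)\quad\text{and}\quad\varepsilon(e)=\vac.
\end{equation*}
As $V_0=\CC\vac$, the space $\Hom_V(V,C)$ is spanned by a morphism $\eta$ with $\varepsilon\eta=\id$. The weights of $C$ are integers, so its twist is trivial.

\begin{lem}\label{lem:frob}
$C$ is a commutative Frobenius algebra in $\Rep(V)$ with unit $\eta$, counit $\varepsilon$ and comultiplication $\Delta$. Its multiplication $\nabla$ satisfies $\nabla\Delta=\dim(C)\id_C$.
\end{lem}
\begin{proof}
Identities between morphisms out of $C$ can be checked on $e$. Hence Lemma~\ref{lem:assoc} and the remarks preceding it show that $(C,\Delta,\varepsilon)$ is a coassociative, cocommutative coalgebra.

Let $U\in\Irr(V)$, $f\in\Hom_V(C,U)$ and $f'\in\Hom_V(C,U')$. Evaluating on $e$ and using \eqref{eq:ev} we get $\ev\circ(f'\boxtimes f)\circ\Delta=\kappa_U\langle f'(e),f(e)\rangle\varepsilon$, and so
\begin{equation*}
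\ev\circ(f'\boxtimes f)\circ\Delta\eta=\kappa_U\langle f'(e),f(e)\rangle\id_V.
\end{equation*}
This pairing of $f'$ and $f$ is perfect for every $U$. Therefore the copairing $\Delta\eta$ is non-degenerate and identifies $C$ with its dual. The transpose $\nabla$ of $\Delta$ then makes $C$ a commutative Frobenius algebra with unit $\eta$.

The morphism $\nabla\Delta$ is $C$-linear and thus determined by $\nabla\Delta\eta\in\CC\eta$. So it is the scalar $\varepsilon\nabla\Delta\eta$. For a commutative Frobenius algebra with trivial twist this scalar is $\dim(C)$ (see \cite{KO02}, Section~1).
\end{proof}

\minisec{Step: Idempotent}
It remains to exploit that idempotents of weight zero are translation-invariant (cf.\ \cite{DM04}).

\begin{oframed}
\begin{thm}\label{thm:unitary}
Let $V$ satisfy Assumption~\ref{ass:n} and let $\Rep(V)$ be unitary. Then $V$ satisfies Assumption~\ref{ass:p}.
\end{thm}
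\end{oframed}
\begin{proof}
A commutative, associative algebra in $\Rep(V)$ with trivial twist and injective unit is a \voa{} extending $V$ (\cite{HKL15}, Theorem~3.2, see also \cite{CKM24}). For $C$ the vertex operators are $\nabla\circ\Y$. Proposition~\ref{prop:pseudo} gives $\dim(C)>0$, and we set $p:=e/\dim(C)$. By Lemma~\ref{lem:frob},
\begin{equation*}
p_{-1}p=\nabla\mu(p,p)=\frac{\nabla\Delta(e)}{\dim(C)^2}=p.
\end{equation*}
Moreover, $p_kp=0$ for $k\geq0$, as $C$ has no negative weights. So $p$ generates a commutative vertex algebra, i.e.\ a commutative, associative algebra with the derivation $L_{-1}$. A derivation of a commutative algebra annihilates idempotents. Hence $L_{-1}e=0$.

Now let $U\in\Irr(V)$ contain a non-zero vector $u$ of weight zero. Then $u=f(e)$ for some morphism $f$, and so $L_{-1}u=0$. For such a vector, $v\mapsto v_{-1}u$ is a non-zero module homomorphism $V\to U$ (\cite{Li94}, see \cite{LL04}, Section~4.7). Thus $U\cong V$.
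\end{proof}

\section{Orbifold Construction}

In this section we draw the consequences for orbifold theory, first for arbitrary finite groups and then in the setting of \cite{Moe16}.

Let $V$ satisfy Assumption~\ref{ass:n} and let $G$ be a finite group of automorphisms. Then $V^G$ satisfies Assumption~\ref{ass:n}. This is proved in \cite{Miy15,CM16} for solvable $G$ and in \cite{Rie26}, Theorem~1.4, in general. Moreover, every irreducible $V^G$-module is a submodule of an irreducible $g$-twisted $V$-module for some $g\in G$ (\cite{DRX17}, Theorem~3.3 and Remark~3.4, see also \cite{McR21}). Only the non-solvable case of the next theorem depends on \cite{Rie26}.

\begin{oframed}
\begin{thm}\label{thm:descent}
Let $V$ satisfy Assumption~\ref{ass:n} and let $G$ be a finite group of automorphisms of $V$. Then:
\begin{enumerate}
\item $\rmin(V^G)=\rmin(V)$, and every irreducible $V^G$-module of this conformal weight is contained in an untwisted irreducible $V$-module of the same conformal weight.
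\item If $V$ satisfies Assumption~\ref{ass:p}, then so does $V^G$.
\end{enumerate}
\end{thm}
\end{oframed}
\begin{proof}
Restriction of modules shows that $\rmin(V^G)\leq\rmin(V)$. Let $N\in\Irr(V^G)$ with $\rho(N)\leq\rmin(V)$ and embed $N$ into an irreducible $g$-twisted module $M$. Then $\rho(M)$ is real and $\rho(M)\leq\rho(N)\leq\rmin(V)$. Theorem~\ref{thm:main} forces $g=\id$, and hence both inequalities are equalities. This proves the first item. Under Assumption~\ref{ass:p} it follows that $M\cong V$ and that $N$ contains the vacuum, so $N\cong V^G$.
\end{proof}

In particular, for nice, holomorphic $V$ and any finite $G$, every condensable algebra in $\Rep(V^G)$ is a nice \voa{} satisfying Assumption~\ref{ass:p} (apply \cite{MR24}, Proposition~2.19, to $V^G$).

\minisec{Special Case: $V$ Holomorphic, $G$ Cyclic}
\begin{ass}{O}[Orbifold Assumption]\label{ass:o}
$V$ is holomorphic and satisfies Assumption~\ref{ass:n}, and $G=\langle\sigma\rangle$ is generated by an automorphism of order $n$.
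\end{ass}
In this case the $n^2$ irreducible $V^G$-modules $W^\gamma$ are simple currents and are indexed by the fusion group $F$, on which $Q_\rho(\gamma)=\rho(W^\gamma)+\Z$ is a non-degenerate quadratic form (\cite{Moe16}, Corollary~4.7.11). No positivity is assumed for this.

\begin{oframed}
\begin{thm}[Orbifold Construction]\label{thm:orb}
Let $V$ and $G=\langle\sigma\rangle$ be as in Assumption~\ref{ass:o}. Then:
\begin{enumerate}
\item $V^G$ satisfies Assumption~\ref{ass:p}.
\item $\bigoplus_{\gamma\in F}W^\gamma$ is an abelian intertwining algebra with associated quadratic form $-Q_\rho$.
\item For every isotropic subgroup $I\leq F$ the sum $V_I=\bigoplus_{\gamma\in I}W^\gamma$ is a \voa{} extending $V^G$ and satisfying Assumptions \ref{ass:n} and \ref{ass:p}. It is holomorphic if and only if $I=I^\bot$.
\item If $n\geq2$, then $\rho(V(\sigma))\in(1/n^2)\Z_{>0}$. For each $n\geq2$, every number in this set occurs for some $V$ and $\sigma$.
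\end{enumerate}
\end{thm}
\end{oframed}
\begin{proof}
The first item follows from Theorem~\ref{thm:descent}, and also from Corollary~\ref{cor:grouplike}. It is the only hypothesis beyond Assumption~\ref{ass:o} in Theorems 4.9.1 and 4.9.2 of \cite{Moe16}. These, together with Theorem~3.5.1 there, give the second and third item.

By \cite{Moe16}, Theorem~4.7.3, $\rho(V(\sigma))\in(1/n^2)\Z$, and this number is positive by Corollary~\ref{cor:conj}. Conversely, let $r\geq1$, let $\delta$ be a root of the lattice $E_8$ and set $\lambda:=(\delta,\ldots,\delta)\in L:=E_8^r$. The automorphism $\sigma:=\e^{2\pi\ii\lambda(0)/n}$ of $V_L$ has order $n$, since $\langle\lambda,L\rangle=\Z$. The conformal weight of $V_L(\sigma)$ is the minimum of $\langle v,v\rangle/2$ on the coset $\lambda/n+L$ (see \cite{Moe18}, Section~4.2). For non-zero $v\in E_8$,
\begin{equation*}
|v+\delta/n|\geq\sqrt2(1-1/n)\geq\sqrt2/n=|\delta/n|.
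\end{equation*}
So the minimum is attained at $\lambda/n$ and equals $r/n^2$.
\end{proof}

\begin{thebibliography}{CKM24}\small
\bibitem[CKM24]{CKM24} T.~Creutzig, S.~Kanade and R.~McRae. Tensor categories for vertex operator superalgebra extensions. \emph{Mem. Amer. Math. Soc.}, 295, 2024.
\bibitem[CM16]{CM16} S.~Carnahan and M.~Miyamoto. Regularity of fixed-point vertex operator subalgebras. arXiv:1603.05645, 2016.
\bibitem[DJX13]{DJX13} C.~Dong, X.~Jiao and F.~Xu. Quantum dimensions and quantum Galois theory. \emph{Trans. Amer. Math. Soc.}, 365:6441--6469, 2013.
\bibitem[DLM00]{DLM00} C.~Dong, H.~Li and G.~Mason. Modular-invariance of trace functions in orbifold theory and generalized Moonshine. \emph{Comm. Math. Phys.}, 214:1--56, 2000.
\bibitem[DM97]{DM97} C.~Dong and G.~Mason. On quantum Galois theory. \emph{Duke Math. J.}, 86:305--321, 1997.
\bibitem[DM04]{DM04} C.~Dong and G.~Mason. Local and semilocal vertex operator algebras. \emph{J. Algebra}, 280:350--366, 2004.
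\bibitem[DRX17]{DRX17} C.~Dong, L.~Ren and F.~Xu. On orbifold theory. \emph{Adv. Math.}, 321:1--30, 2017.
\bibitem[EMS20]{EMS20} J.~van Ekeren, S.~M\"oller and N.~R. Scheithauer. Construction and classification of holomorphic vertex operator algebras. \emph{J. Reine Angew. Math.}, 759:61--99, 2020.
\bibitem[ENO05]{ENO05} P.~Etingof, D.~Nikshych and V.~Ostrik. On fusion categories. \emph{Ann. of Math.}, 162:581--642, 2005.
\bibitem[FHL93]{FHL93} I.~Frenkel, Y.-Z. Huang and J.~Lepowsky. On axiomatic approaches to vertex operator algebras and modules. \emph{Mem. Amer. Math. Soc.}, 104, 1993.
\bibitem[FLM88]{FLM88} I.~Frenkel, J.~Lepowsky and A.~Meurman. \emph{Vertex Operator Algebras and the Monster}. Academic Press, 1988.
\bibitem[Gan03]{Gan03} T.~Gannon. Comments on nonunitary conformal field theory. \emph{Nuclear Phys. B}, 670:335--358, 2003.
\bibitem[HKL15]{HKL15} Y.-Z. Huang, A.~Kirillov Jr. and J.~Lepowsky. Braided tensor categories and extensions of vertex operator algebras. \emph{Comm. Math. Phys.}, 337:1143--1159, 2015.
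\bibitem[Hua05]{Hua05} Y.-Z. Huang. Differential equations and intertwining operators. \emph{Commun. Contemp. Math.}, 7:375--400, 2005.
\bibitem[Hua08a]{Hua08a} Y.-Z. Huang. Vertex operator algebras and the Verlinde conjecture. \emph{Commun. Contemp. Math.}, 10:103--154, 2008.
\bibitem[Hua08b]{Hua08b} Y.-Z. Huang. Rigidity and modularity of vertex tensor categories. \emph{Commun. Contemp. Math.}, 10:871--911, 2008.
\bibitem[KO02]{KO02} A.~Kirillov Jr. and V.~Ostrik. On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories. \emph{Adv. Math.}, 171:183--227, 2002.
\bibitem[Li94]{Li94} H.~Li. Symmetric invariant bilinear forms on vertex operator algebras. \emph{J. Pure Appl. Algebra}, 96:279--297, 1994.
\bibitem[LL04]{LL04} J.~Lepowsky and H.~Li. \emph{Introduction to Vertex Operator Algebras and Their Representations}. Birkh\"auser, 2004.
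\bibitem[McR21]{McR21} R.~McRae. Twisted modules and $G$-equivariantization in logarithmic conformal field theory. \emph{Comm. Math. Phys.}, 383:1939--2019, 2021.
\bibitem[Miy15]{Miy15} M.~Miyamoto. $C_2$-cofiniteness of cyclic-orbifold models. \emph{Comm. Math. Phys.}, 335:1279--1286, 2015.
\bibitem[M\"ol16]{Moe16} S.~M\"oller. \emph{A Cyclic Orbifold Theory for Holomorphic Vertex Operator Algebras and Applications}. Dissertation, TU Darmstadt, 2016. arXiv:1611.09843.
\bibitem[M\"ol18]{Moe18} S.~M\"oller. Orbifold vertex operator algebras and the positivity condition. arXiv:1803.03702, 2018.
\bibitem[MR24]{MR24} S.~M\"oller and B.~C. Rayhaun. Equivalence relations on vertex operator algebras, II: Witt equivalence and orbifolds. arXiv:2410.18166, 2024.
\bibitem[Rie26]{Rie26} A.~Riesen. Associated varieties of finite-group orbifolds. arXiv:2611.03611, 2026.
\bibitem[VOA26]{Rib26} VOA realization of modular subcategories and a ribbon obstruction. Preprint, arXiv:2612.17002, 2026.
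\bibitem[Zhu96]{Zhu96} Y.~Zhu. Modular invariance of characters of vertex operator algebras. \emph{J. Amer. Math. Soc.}, 9:237--302, 1996.
\end{thebibliography}

\end{document}
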